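# Strange Duality for sheaves with large discriminants on regular surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Le Potier's Strange Duality morphism is an isomorphism on every smooth projective complex surface with $H^1(\mathcal O)=0$, for orthogonal pairs with large discriminants whose ranks differ by at least two. The surface may be of general type, and the ratio of the discriminants is unrestricted. The proof uses the Grothendieck trace on derived moduli spaces of pairs. It also gives a vanishing theorem for theta line bundles.

## 1. Introduction

This paper grew out of the question left open by Makarova's construction of the Strange Duality morphism over quasi-polarized K3 surfaces [Ma]: when is this morphism an isomorphism? For curves the question was settled by Belkale [Be] and by Marian and Oprea [MO1]. For surfaces it is a conjecture of Le Potier [LP]. It is known for a pair of Hilbert schemes [MO2], for many pairs on generic K3 and abelian surfaces [MO3], [BMOY], and for special families on rational surfaces [Da], [Ab], [Yu]. Injectivity has been obtained in further cases by counting points of finite Quot schemes [BGJ], [GL1]. In higher rank these arguments rely on the geometry of the particular surface, and we know of no published higher rank result on surfaces of general type.

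Let $(X,H)$ be a polarized smooth projective complex surface with $H^1(\mathcal O_X)=0$. A *class* is a choice of rank, determinant and Euler characteristic. We write $M_v$ for the moduli space of slope stable torsion-free sheaves of class $v$, and $\mu(v)$, $\Delta(v)$ for the slope and the discriminant. Suppose that $\chi(v\otimes w)=0$ and that $\mu(v)+\mu(w)$ is large. The determinant of the two-term complex $\mathrm R\Gamma(E\otimes F)$ is a section $\theta$ of a line bundle $\Theta_w\boxtimes\Theta_v$ on $M_v\times M_w$. It defines the Strange Duality morphism
$$\mathbf D:H^0(M_w,\Theta_v)^\vee\longrightarrow H^0(M_v,\Theta_w).$$

**Theorem 1.1** (Section 3.5). *Fix ranks $s\ge1$ and $r\ge s+2$, and line bundles $L,L'$. There is a constant $C$ such that $\mathbf D$ is an isomorphism for all classes $v,w$ of ranks $r,s$ satisfying*
$$\det v\in L+\mathbb ZH,\quad \det w\in L'+\mathbb ZH,\quad \chi(v\otimes w)=0,\quad \mu(v)+\mu(w)>0,\quad \Delta(v),\Delta(w)\ge C.$$

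In this range the Gieseker moduli spaces are normal and differ from $M_v,M_w$ in codimension at least two. So the theorem also holds for them, whenever the theta bundles descend.

The proof never counts sections, but it does identify their number. Put $\alpha=v^\vee\otimes K_X$. The spaces $M_\alpha$ and $M_v$ agree in codimension one, and $\Theta_w$ corresponds to a determinant line bundle on $M_\alpha$.

**Theorem 1.2** (Theorem 3.3 and Section 3.5). *Fix $q$. For $C$ large and $v,w$ as above, $H^i(M_\alpha,\Theta_w)=0$ for $0<i\le q$. Suppose in addition that $\Delta(v)\ge C(\mu(v)+\mu(w))$ and that slope semistable sheaves of class $\alpha$ are stable. Then all higher cohomology vanishes, and both sides of $\mathbf D$ have dimension $\chi(M_\alpha,\Theta_w)$.*

The starting idea is the enumerative method of [Be], [MO1], [BGJ], in which a theta function vanishes at all points of a finite Quot scheme except one. We fix a general bundle $N$ of rank $r-s$ and consider the space of sequences $0\to N\to A\to B\to0$ with $A$ of class $\alpha$. This space has virtual dimension zero but need not be finite, so we replace the sum over its points by the Grothendieck trace. Degenerating $N$ turns $\theta$ into the class of a diagonal, in the spirit of [Mk]. The main geometric task is to control every cokernel $B$ that occurs.

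**Remark 1.3.** We do not treat irregular surfaces or ranks with $|r-s|\le1$; the proof needs $N$ to be a stable vector bundle of large discriminant. We also neither assume nor prove in general that $\theta\ne0$. It is nonzero, for example, when $\gcd(r,s)=1$, $\det v\in r\mathbb ZH$ and $\det w\in s\mathbb ZH$. Indeed, the classes are then represented by $I_Z(a)^{\oplus r}$ and $I_{Z'}(b)^{\oplus s}$. Their tensor product is acyclic for general $Z,Z'$, and they deform to stable sheaves by Lemma 2.1.

**Outline of the paper.** Section 2 studies maps from a general bundle to a nearly semistable sheaf, and shows that their cokernels lie in a well-behaved stack. Section 3 uses traces to prove that $\mathbf D$ is surjective, and then to bound the dimension of its source.

**Conventions.** We take $H$ very ample and put $K=K_X$, $p=h^2(\mathcal O_X)$, $h=H/\sqrt{H^2}$, and
$$d=c_1\cdot h,\qquad \mu=d/\mathrm{rk},\qquad \Delta=(c_1^2-2\,\mathrm{rk}\,\mathrm{ch}_2)/(2\,\mathrm{rk}^2).$$
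Stability means slope stability. For pure one-dimensional sheaves we use the slope $\nu=\mathrm{ch}_2/d$. The *slopes* of a sheaf are those of its Harder–Narasimhan (HN) factors. Duals and zero loci are derived.

The classes indexing our moduli spaces have bounded rank, and determinants in a fixed finite set of cosets of $\mathbb ZH$. There is a large parameter $t$. Implied constants may depend on constants fixed earlier in an argument, but dependence on the parameter $e$ is always displayed, as in $O_e(1)$. Lower bounds for $t$ and for the discriminants are chosen last, so $O_e(1)\le t$. "Of order $t$" means bounded between two positive multiples of $t$.

We freely use Bogomolov's inequality, the Grauert–Mülich theorem and the Le Potier–Simpson bound [HL, Ch. 3]. The last one bounds $\hom(F,F')$ for torsion-free sheaves in terms of their ranks and an upper bound for $\mu_{\max}(F')-\mu_{\min}(F)$.

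## 2. Maps from a general vector bundle

In this section $\alpha,\beta$ are classes of ranks $r\ge s+2\ge3$ and nonnegative discriminants, with
$$t=\mu(\beta)-\mu(\alpha)\gg0,\qquad \chi(\beta,\alpha)=O(t).$$
Put $n=r-s$ and $R=r+s$. The class $\alpha-\beta$ has rank $n$ and slope $\mu(\alpha)-st/n$. By Riemann–Roch,
$$\Delta(\alpha)+\Delta(\beta)=\tfrac12t^2+O(t),\qquad n^2\Delta(\alpha-\beta)=r^2\Delta(\alpha)+s^2\Delta(\beta)+O(t).\tag{2.1}$$
Our goals are Proposition 2.7, which controls the cokernels of maps from a general bundle of class $\alpha-\beta$, and Proposition 2.8, which shows that a general sheaf of class $\beta$ is such a cokernel.

### 2.1. Two stacks of sheaves

A *tower* on a sheaf $N$ is a finite filtration, by complexes of subbundles, of a complex of vector bundles quasi-isomorphic to $N$. Let $F_1,\dots,F_k$ be its factors, starting with the subobject. Let $\mathfrak p\to \mathrm R\mathcal Hom(N,N)$ be the complex of filtered endomorphisms and $\mathfrak q$ the quotient. Thus $\mathfrak q$ is built from the $\mathrm R\mathcal Hom(F_i,F_j)$ with $i<j$. For a filtration by subsheaves, the stack of filtered sheaves has local dimension at most
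$$h^1(\mathfrak p)-h^0(\mathfrak p)\le-\chi(N,N)+\chi(\mathfrak q)+\sum_{i\le j}\hom(F_i,F_j\otimes K).\tag{2.2}$$

For a class $\alpha$ of any positive rank, let $\mathcal A(\alpha,e)$ be the stack of torsion-free sheaves of class $\alpha$ with $\mu_{\max}\le\mu(\alpha)+e$. Let $\mathcal B(\beta,e)$ be the stack of sheaves $B$ of class $\beta$ whose torsion $T$ is zero or pure of dimension one, and which satisfy
$$d(T)\le e,\qquad \nu_{\max}(T)\le\mu(\beta)-t/2,\qquad \mu_{\min}(B/T)\ge\mu(\beta)-e.$$
These conditions are constructible and preserved by generization, hence open, and they define bounded families. We give both stacks their quasi-smooth derived structure, as fibers of the determinant map to the derived Picard scheme [STV].

**Lemma 2.1.** *Fix $e$ and $q$. If the discriminants and $t$ are large, both stacks are classical, integral and locally complete intersections. The sheaves that have torsion, or have a subsheaf of smaller rank and slope at least $\mu-e$, lie in codimension at least $q+2$. In rank $r\ge2$, the stable sheaves that are not locally free lie in codimension at least $r-1$.*

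*Proof.* By Gieseker–Li and O'Grady, for large discriminant the stable locus is nonempty, irreducible, normal and of the expected dimension [HL, Ch. 9].

For a saturated subsheaf as in the statement, Bogomolov's inequality and the Hodge index theorem give $-\chi(\mathfrak q)\ge\Delta-O_e(1)$. If $T\neq0$, filter $B$ by the HN factors of $T$ followed by $B/T$. Then
$$-\chi(\mathfrak q)=s\,d(T)\big(\mu(\beta)-\nu(T)\big)+O_e(1)\ge s\,d(T)\,t/2-O_e(1).$$
In both cases the last sum in (2.2) is $O_e(1)$, so these loci have large codimension. The stacks therefore have the expected dimension. Hence they are classical local complete intersections, and they are integral.

The last assertion follows by stratifying by the length $l$ of the quotient of the double dual, since the Quot scheme of length $l$ quotients of a rank $r$ bundle has dimension $l(r+1)$. ∎

### 2.2. Towers on a general bundle

Fix a countable algebraically closed field $k_0\subset\mathbb C$ over which $X$ and all its line bundles are defined. *Generic* means generic over $k_0$. Generic points of an irreducible $k_0$-variety are Zariski dense and conjugate under $\mathrm{Aut}(\mathbb C/k_0)$.

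The *defect* $\mathrm{def}(N)$ of a stable bundle is $\mathrm{ext}^1(N,N)$ minus the dimension of the smallest $k_0$-subvariety of its moduli space containing it. For large discriminant, it is $O(1)$ when that subvariety has codimension at most one. The next lemma is a form of the tangent space argument used for Segre strata; compare [GL2].

**Lemma 2.2.** *Consider a tower on a stable bundle $N$ with $H^j(\mathfrak q)=0$ for all odd $j\ne1$. Then*
$$-\chi(\mathfrak q)\le\mathrm{def}(N)+\sum_i\mathrm{ext}^2(F_i,F_i)+h^0(\mathfrak q\otimes K)-h^0(\mathfrak q).$$

*Proof.* A derivation of $\mathbb C$ over $k_0$ deforms the whole tower to first order. The resulting classes in $\mathrm{Ext}^1(N,N)$ come from $H^1(\mathfrak p)$, and they span a subspace of codimension at most $\mathrm{def}(N)$. Hence $h^1(\mathfrak q)\le\mathrm{def}(N)+h^2(\mathfrak p)$.

The complex $\mathfrak p$ is an extension of $\bigoplus \mathrm R\mathcal Hom(F_i,F_i)$ by $\mathfrak q^\vee$, and $h^2(\mathfrak q^\vee)=h^0(\mathfrak q\otimes K)$. Finally, $-\chi(\mathfrak q)\le h^1(\mathfrak q)-h^0(\mathfrak q)$. ∎

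Fix a large $m_0$, and take general curves $\Gamma_1\in|m_0H|$ and $\Gamma_2\in|m_0H-K|$. The difference $h^0(\mathfrak q\otimes K)-h^0(\mathfrak q)$ is at most the total dimension of the cohomology of $\mathfrak q(\Gamma_1)$ restricted to $\Gamma_1$ and to $\Gamma_2$.

**Lemma 2.3.** *Let $N$ be a stable bundle with $\mathrm{def}(N)=O(1)$. If $T$ is semistable of dimension one, $d(T)\le e$ and $\mathrm{Ext}^1(T,N)\ne0$, then $\nu(T)\le\mu(N)+O_e(1)$.*

*Proof.* Divide a nonsplit extension by its torsion. This gives a torsion-free $N^+\supset N$ such that $T'=N^+/N$ is a nonzero quotient of $T$. The sheaf $T'$ is pure of dimension one because $N$ is locally free.

Apply Lemma 2.2 to the tower whose factors are the HN factors of $T'$, shifted by $[-1]$, followed by $N^+$. The right side is $O_e(1)$. The left side is $\mathrm{rk}(N)\,d(T')(\nu(T')-\mu(N))+O_e(1)$. Since $\nu(T)\le\nu(T')$, the claim follows. ∎

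### 2.3. The basic inequality

Choose a real number $z$ and twist all Chern characters by $\exp(-zh)$. Until the end of Section 2.4, slopes and degrees are twisted in this way. We write $(g,d,c)$ for the rank, degree and second Chern character after twisting, and set
$$\langle x,x'\rangle=dd'-gc'-g'c.$$
Bogomolov's inequality gives $2gc\le d^2$ for semistable torsion-free sheaves and their duals. A *test bundle* is a power of $\mathcal O(H)$ of twisted slope $O(1)$.

Call a torsion-free sheaf of bounded rank *moderate* if its slopes are $O(t)$ and $c\ge-O(t^2)$. Suppose its class is a sum of classes of torsion-free sheaves, or duals of such, with slopes $O(t)$. By Bogomolov's inequality and the Hodge index theorem, every summand is then moderate, with twisted $c_1=O(t)$ and $\Delta=O(t^2)$.

A semistable moderate sheaf $F$ has slopes $O(t)$ on both $\Gamma_1$ and $\Gamma_2$. For $\Gamma_1$ this is Grauert–Mülich. For $\Gamma_2$, let $h'$ be its normalized class, which is close to $h$. Let $F_i$ be the $h'$-HN factors of $F$ and put $\xi_i=c_1(F_i)/\mathrm{rk}F_i-c_1(F)/\mathrm{rk}F$. Semistability for $h$ gives $|\xi_i\cdot h'|\le\varepsilon\max_j|\xi_j|$ with $\varepsilon$ small. Bogomolov's inequality gives $-\sum\mathrm{rk}(F_i)\,\xi_i^2\le 2\,\mathrm{rk}(F)\Delta(F)$. So $\xi_i=O(t)$, and Grauert–Mülich applies again.

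For a filtration of $F$ with semistable torsion-free factors of nonincreasing slopes, put $V(F)=\sum_{i<j}\langle F_i,F_j\rangle$. By default we use the HN filtration.

**Lemma 2.4.** *Let $F$ be moderate, with $\hom(F,M)=O(t)$ for some test bundle $M$. If $\mu_{\max}(F)\le O_e(1)$, then $c(F)\le O(t)$. If $\mu_{\max}(F)\le0$, then $V(F)\ge-O(t)$; if moreover there are at least two factors, then $V(F)\ge-c(F)-O(t)$.*

*Proof.* We have $\mathrm{ext}^2(F,M)=O_e(1)$ and $\chi(F,M)=c(F)+O(t)$. This proves the first claim, for $F$ and also for its quotients $F_{>i}$. Now
$$V(F)=\sum_i\Big(\sum_{j>i}(d_id_j-g_jc_i)-g_i\,c(F_{>i})\Big).$$
The slopes are nonpositive and nonincreasing, so $d_id_j-g_jc_i\ge g_j(d_i^2/2g_i-c_i)\ge0$. Hence each summand is at least $-O(t)$. If $F_{>1}\neq0$, the first summand is at least $-c(F_1)-c(F_{>1})-O(t)$. ∎

Let $N$ be a moderate stable bundle of rank $n$, with negative slope and defect $O(t)$. Let $f:N\to A'$ be a nonzero map to a moderate sheaf, and let $G$ be its cokernel modulo torsion. We call $f$ *admissible* if:

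- $\mu_{\max}(A')\le y<\mu_{\min}(G)$ for some $0\le y\le O_e(1)$;
- either $G=0$ or $-\mu(N)$ is of order $t$.

We factor $f$ through a chain of torsion-free sheaves
$$N=I_0\to I_1\to\dots\to I_{k'}\subset\dots\subset I_k=A'.$$
Let $I_{k'}\subset A'$ be the preimage of the zero-dimensional torsion of $\operatorname{coker}f$. The fiber of $N\to I_{k'}$ has Tor-amplitude $[0,1]$ and is a vector bundle away from finitely many points. So it is the dual of a torsion-free sheaf. Dualizing the HN filtration of that sheaf gives a filtration with factors $N^1,\dots,N^{k'}$, whose slopes decrease and are at most $\mu(N)$.

For $i\le k'$, let $I_i$ be the cone of the map from the $i$-th step of this filtration to $N$. It is a sheaf of projective dimension at most one, locally free away from finitely many points, hence torsion-free. The remaining $I_i$ are the preimages of the HN filtration of the torsion $T$ of $A'/I_{k'}$, followed by that of $G$. All the $I_i$ are moderate, with $\mu_{\max}(I_i)\le\max(\mu(N),\mu_{\max}(A'))$. The map $f$ is injective exactly when $k'=0$.

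Write
$$x_i=[I_i]-[I_{i-1}]=(g_i,d_i,c_i),\qquad \rho_i=\mathrm{rk}\,I_i,\qquad C_i=-c(I_i),$$
so that $c_i=C_{i-1}-C_i$. For $i\le k'$ put $n_i=-g_i$. All $d_i$ are positive. Put
$$D=\sum_id_i=O(t),\qquad D'=\sum_{i\le k'}d_i,\qquad \bar d=-d(A'),$$
$$S=\sum_{i\le k'}\Big(\sum_{j<i}d_jd_i-n_ic_i\Big),\qquad S'=\sum_{i>k'}\Big(\sum_{k'<j<i}(d_jd_i-g_jc_i)+g_iC_{i-1}\Big).$$

**Proposition 2.5.** *For an admissible map,*
$$S+S'+V(A')+D'(D-D')+D\bar d+nC_0-(2\rho_k-\rho_{k'})C_k\le O(t).\tag{2.3}$$
*Moreover,*
$$S\ge\tfrac12\sum_{j<i\le k'}d_jd_i+\sum_{i\le k'}n_i(C_i-C_0),\qquad S'\ge\tfrac12\sum_{k'<j<i}d_jd_i+\sum_{i>k'}g_iC_{i-1}.\tag{2.4}$$

*Proof.* The chain gives a tower on $N$. Its factors are, in order, the $N^i$, the shifted HN factors $T_i[-1]$ and $G_i[-1]$ of $T$ and $G$, and the HN factors $A'_i$ of $A'$.

*Step 1: Lemma 2.2 applies.* On a smooth surface, a torsion-free sheaf has no higher Tor with a torsion-free or pure one-dimensional sheaf. So odd cohomology of $\mathfrak q$ outside degree one could only come from $\mathrm{Hom}(T_i,A'_j)$, $\mathrm{Hom}(G_i,A'_j)$ or $\mathrm{Ext}^2(N^i,G_j)$. The first group is zero, and the other two vanish by slopes.

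*Step 2: the error terms are $O(t)$.* There are boundedly many factors of nonzero rank. Each has $\mathrm{ext}^2=O(1)$ and has slopes $O(t)$ on $\Gamma_1,\Gamma_2$.

On a general curve $\Gamma$ of bounded degree, $T|_\Gamma$ has length $O(t)$. It is a subquotient of $A'|_\Gamma$, so it is locally generated by $\mathrm{rk}\,A'$ elements. The same holds for each $T_i|_\Gamma$, with length $O(d(T_i))$. Since $\mathrm{Hom}(T_i,T_i(-H))=0$, restriction to a curve gives
$$\hom(T_i,T_i\otimes K)\le\hom(T_i,T_i(m_0H))=O(d(T_i)).$$

Likewise $\dim\mathrm{End}(T|_\Gamma)=O(t)$. The complex of filtered endomorphisms of $T|_\Gamma$ has $h^1=h^0\le\dim\mathrm{End}(T|_\Gamma)$. So the part of $\mathfrak q|_\Gamma$ involving two torsion factors has total cohomology $O(t)$. The remaining parts are bundles of bounded rank and slopes $O(t)$, and sheaves of total length $O(t)$. Lemma 2.2 now gives $-\chi(\mathfrak q)\le O(t)$.

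*Step 3: the computation.* In Riemann–Roch, the terms involving the Todd class sum to $O(t)$. If $\xi_i$ is the component of $c_1(F_i)$ orthogonal to $h$, then $\sum_{i<j}\xi_i\xi_j\ge\frac12(\sum\xi_i)^2\ge-O(1)$. Hence
$$-\chi(\mathfrak q)\ge\sum_{i<j}\langle F_i,F_j\rangle-O(t).\tag{2.5}$$
The sum equals
$$V(A')-\sum_i\langle x_i,I_i\rangle=V(A')+D\bar d+\sum_{j<i}d_jd_i+\sum_i(\rho_ic_i-g_iC_i).$$
With $\gamma_i=\rho_i-\rho_{k'}$, we have
$$\rho_ic_i-g_iC_i=\begin{cases}-n_ic_i+\rho_{i-1}C_{i-1}-\rho_iC_i,&i\le k',\\ g_iC_{i-1}-\gamma_{i-1}c_i+\rho_{k'}c_i+2(\gamma_{i-1}C_{i-1}-\gamma_iC_i),&i>k'.\end{cases}$$
Summing gives (2.3).

For $j<i\le k'$, Bogomolov's inequality and the ordering of slopes give $-n_ic_j\le n_id_j^2/2n_j\le d_jd_i/2$. Thus $n_i(C_{i-1}-C_0)\le\frac12\sum_{j<i}d_jd_i$. For $k'<j<i$ they give $g_jc_i\le d_jd_i/2$. This proves (2.4). ∎

### 2.4. Controlling the cokernels

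Let $N$ be a stable bundle of class $\alpha-\beta$ and defect $O(t)$. Choose the twist $z$ so that $c(N)=0$ and $\mu(N)<0$. By (2.1), $-\mu(N)$ is of order $t$.

**Lemma 2.6.** *There is a test bundle $M$ of nonpositive slope with $\mathrm{Hom}(N,M)=0$.*

*Proof.* Let $M_1$ be the smallest power of $\mathcal O(H)$ receiving a nonzero map from $N$, and let $-x$ be its slope. We must show $x\le O(1)$, so assume $x>0$.

Temporarily use the twist for which $M_1$ has slope zero, and apply Proposition 2.5 to $N\to M_1$. Each $I_i$ is generically a quotient of $N$, so it has no nonzero map to $M_1(-H)$. Lemma 2.4 gives $C_i\ge-O(t)$. Then $S\ge-(n-1)C_0-O(t)$, $S'\ge0$ and $\bar d=C_k=0$. So (2.3) gives $C_0\le O(t)$.

In the original twist, $x<|\mu(N)|$ and $C_0=nx(|\mu(N)|-x/2)\ge nx|\mu(N)|/2$. Hence $x=O(1)$. ∎

For a real $y\ge\mu(\alpha)$, a *$y$-pair* is a nonzero map $f:N\to A$, where $A$ is torsion-free of class $\alpha$ with $\mu_{\max}(A)\le y$, and all torsion-free quotients of $\operatorname{coker}f$ have slope at least $y$.

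**Proposition 2.7.** *Assume one of the following.*

(a) *$\Delta(\alpha)\ge\kappa t$ for a sufficiently large constant $\kappa$, and $y=\mu(\alpha)$.*

(b) *$\Delta(\alpha)=O(t)$, and $y=\mu(\alpha)+e$ for a sufficiently large constant $e$, chosen so that no sheaf of rank at most $r$ has slope $y$.*

*Then every $y$-pair is injective. The torsion $T$ of its cokernel $B$ is zero or pure of dimension one, $d(T)=O(1)$, and $\mu_{\min}(B/T)\ge\mu(\beta)-O(1)$.*

*Proof.* Purity follows from injectivity, since $B$ then has projective dimension at most one.

Write the twisted classes as $\alpha=(r,-ra,-m)$ and $\beta=(s,sb,-m)$. Then $a+b=t$, and $ra+sb=-d(N)$ is of order $t$. From $\chi(\beta,\alpha)=O(t)$ we get $m=rsab/R+O(t)$, and hence
$$2R\,\Delta(\alpha)=a(ra+sb+st)+O(t),\qquad 2R\,\Delta(\beta)=b(ra+sb+rt)+O(t).$$
Thus $b\ge-O(1)$. In case (b) we have $a=O(1)$. In case (a) the number $a$ exceeds any prescribed constant once $\kappa$ is large.

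For any admissible map, Lemma 2.6 and the positivity of the slopes of $G$ give $\mathrm{Hom}(I_i,M)=0$ for all $i$. So $C_i\ge-O(t)$ by Lemma 2.4. As $C_0=0$, also $S,S'\ge-O(t)$. Note that $d_i$ is of order $t$ for $i\le k'$.

*Case (b).* The map $f$ is admissible. We have $D=sb$, $\bar d=O(1)$, $C_k=m=O(t)$, and $V(A)\ge-O_e(1)$ by Bogomolov's inequality. So (2.3) and (2.4) give
$$d_k(D-d_k)\le O(t).$$
Here $d_k\ge e-a$ and $D$ is of order $t$. For large $e$ this forces $D-d_k=O(1)$. Hence $k'=0$ and $d(T)=O(1)$, and the last HN factor of $B$ has slope at least $b-O(1)$.

*Case (a).* Let $G'$ be the quotient of $\operatorname{coker}f$ by its torsion and its HN factors of positive slope. The slopes of $G'$ lie in $[-a,0]$. Put $A'=\ker(A\to G')$ and $\rho=\mathrm{rk}\,A'$. The map $N\to A'$ is admissible, with $D=sb+|d(G')|$. Semistability of $A$, Bogomolov's inequality and $r/R>1/2$ give
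$$\bar d\ge\rho a,\qquad C_k=m+c(G')\le m+\tfrac a2|d(G')|\le\tfrac rR\,aD+O(t).\tag{2.6}$$
By Lemma 2.4, $V(I_i)\ge-O(t)$ for all $i$.

*Step 1: the contribution of the kernel.* For $1\le i\le k'$, apply (2.3) to the admissible map $N\to I_i$. Since $-d(I_i)\ge\bar d$, we get
$$\rho_iC_i\ge(d_1+\dots+d_i)\,\bar d-O(t).$$
Take $i=1$ and use $C_1\le d_1^2/2n_1$. This gives $\bar d\le(n-1)d_1/2n_1+O(1)\le nd_1/2n_1$. Therefore $d_i/2\ge n_i\bar d/n$ for all $i\le k'$. Let $n'=n-\rho_{k'}$ be the rank of $\ker f$. By (2.4),
$$S+D'(D-D')\ge\sum_{i\le k'}\Big(\frac{d_i}2\sum_{j>i}d_j+\frac{n_i\bar d}{n}\sum_{j\le i}d_j\Big)-O(t)\ge\frac{n'}nD\bar d-O(t).$$
Substituting this and (2.6) into (2.3) yields
$$aD\Big[\rho\Big(1+\frac{n'}n\Big)-\frac rR(2\rho-n+n')\Big]\le O(t).$$
The bracket is linear in $\rho\in[n-n',r]$. Its values at the two endpoints are
$$(n-n')\Big(1+\frac{n'}n-\frac rR\Big)>0\qquad\text{and}\qquad rn'\Big(\frac1n-\frac1R\Big)\ge0.$$
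So either $aD=O(t)$ or $(\rho,n')=(r,0)$.

*Step 2: the case $aD=O(t)$.* Since $a$ is large and $D\ge s(t-a)$, we must have $a>t/2$, and so $D=O(1)$. Then $k'=0$, and $d(T)$, $b$ and $d(G')$ are all $O(1)$. The conclusion follows.

*Step 3: the case $(\rho,n')=(r,0)$.* Now $f$ is injective, $A'=A$, and (2.3) reads $S'\le O(t)$.

If $B/T$ is not semistable, the last summand of $S'$ is at least $-c_k+C_{k-1}-O(t)=m-O(t)$. Then $aD=sab=O(t)$, and Step 2 applies.

If $B/T$ is semistable, then $I_{k-1}$ is the saturation of $N$, and $sC_{k-1}\le S'\le O(t)$. Put $x=-d(I_{k-1})$. Applying (2.3) to $N\to I_{k-1}$ gives $d(T)\,x\le O(t)$. Here $x\ge ra$ is large, and $d(T)+x=-d(N)$ is of order $t$. So $d(T)=O(1)$, which finishes the proof. ∎

### 2.5. A generic sheaf is a cokernel

**Proposition 2.8.** *Suppose that $\Delta(\beta)$ is large and $\Delta(\alpha)\ge\kappa t$ for a sufficiently large constant $\kappa$. Every generic $B\in M_\beta$ fits into an exact sequence*
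$$0\to N\to A\to B\to0,$$
*where $A$ has class $\alpha$, and $N,A$ are stable bundles of defect $O(t)$, with constant independent of $\kappa$. Moreover, if $T$ is semistable of dimension one, $d(T)\le e$ and $\mathrm{Ext}^1(T,N)\ne0$, then $\nu(T)\le\mu(\alpha)+O_e(1)$.*

*Proof.* Put $\alpha_1=\beta+(\alpha-\beta)(-kH)$ for a large constant $k$. Then $\chi(\alpha_1,\beta)$ is of order $t$, and it exceeds any prescribed multiple of $t$ when $k$ is large.

Represent $\alpha_1^\vee$ and $\beta$ by $E_0=\bigoplus L_i\otimes I_{Z_i}$ and $B_0=\bigoplus L'_j\otimes I_{Z'_j}$, with general points. We arrange that, within each sum, the line bundles differ by bounded classes and the lengths differ by at most one. Each summand of $E_0\otimes B_0$ has Euler characteristic $\chi(\alpha_1,\beta)/rs+O(t)$, with constant independent of $k$.

General points impose the maximal number of conditions on a linear system. So for large $k$ the sheaf $E_0\otimes B_0$ is $0$-regular and $H^1(E_0\otimes B_0\otimes K)=0$. For the same reason and by (2.1), $\mathrm{ext}^1(B_0,M)=O(t)$ for a power $M$ of $\mathcal O(H)$ of slope $\mu(\alpha_1)+O(1)$. By Lemma 2.1 and semicontinuity, for a generic pair $(A_1,B)\in M_{\alpha_1}\times M_\beta$,
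$$A_1^\vee\otimes B\text{ is globally generated},\qquad \mathrm{Ext}^1(B,A_1)=0,\qquad \mathrm{ext}^1(B,M)=O(t).$$

A generic map $A_1\to B$ is therefore surjective. Where $B$ is locally free, its rank drops in codimension $n+1\ge3$. If $s=1$, then $B$ needs only two generators at each of its finitely many singular points. Let $N_1$ be the kernel, which is a vector bundle.

Such maps $A_1\to B$ form a family of dimension $-\chi(N_1,N_1)+O(t)$, by (2.1). Passing to the kernel is unramified, because $\mathrm{Ext}^1(B,A_1)=0$. So $N_1$ moves in a family of that dimension.

Suppose that $N_1$ is not stable. Choose a filtration with at least two semistable factors of nonincreasing slopes. By (2.2) and the computation (2.5), $V(N_1)\le O(t)$. On the other hand, twist by $z=\mu(\alpha_1)$. Then $\mu_{\max}(N_1)\le0$ and $\hom(N_1,M)\le\hom(A_1,M)+\mathrm{ext}^1(B,M)=O(t)$. Lemma 2.4 gives
$$V(N_1)\ge-c(N_1)-O(t)=R\,\Delta(\alpha)-O(t).$$
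This is a contradiction for large $\kappa$. So $N_1$ is stable, of defect $O(t)$.

Take a general $\Gamma\in|kH|$, put $N=N_1(\Gamma)$, and let $A$ be the pushout of $A_1$ along $N_1\to N$. It is a bundle of class $\alpha$ lying between $A_1$ and $A_1(\Gamma)$. It is stable by Lemma 2.1 applied to $A_1$.

The generic bundle $A_1$ is recovered from $A$, $\Gamma$ and the quotient $A|_\Gamma\to N|_\Gamma$. Such quotients have at most $\hom(B|_\Gamma,N|_\Gamma)=O(t)$ parameters, so $\mathrm{def}(A)=O(t)$. Finally, $\mathrm{Ext}^1(T,N)\subset\mathrm{Ext}^1(T(-\Gamma),A_1)$ because $B$ is torsion-free, and Lemma 2.3 applies to $A_1$. ∎

## 3. The Strange Duality isomorphism

We now assume $\chi(\beta,\alpha)=0$. For families $B,A$ on $X$, put $\lambda(B,A)=\det\mathrm{RHom}(B,A)$. This line bundle is additive in each argument. Fix sheaves $A_0,B_0$ of classes $\alpha,\beta$, and put
$$\Theta_\alpha=\lambda(-,A_0),\qquad\Theta_\beta=\lambda(B_0,-).$$
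On families with fixed determinant these depend only on the classes. Indeed, two sheaves of the same class differ in $K_0(X)$ by a zero-cycle of degree zero, and $\lambda(\mathcal O_x,A)=\det A|_x$ does not depend on $x$. When $\mathrm{RHom}(B,A)[1]$ has amplitude $[0,1]$, its determinant is a section $\theta(B,A)$ of $\lambda(B,A)$.

### 3.1. Determinant line bundles over derived bases

The identity component of the derived Picard scheme of $X$ is the linear group object
$$P=\operatorname{Spec}\operatorname{Sym}\big(H^2(\mathcal O_X)^\vee[1]\big).$$
Let $\mathcal L$ be the Poincaré bundle on $X\times P$. It has all rational powers. Tensoring with them identifies the derived stack of sheaves of positive rank with the product of $P$ and the stack with fixed determinant. If $p=0$, then $P$ is a point and all these twists can be ignored.

The dualizing complex of $P$ is $\omega_P=\mathcal O_P[-p]$. The ideal of the origin is built from vector spaces in degrees $-1,\dots,-p$. Let $\mathcal F$ be a complex on a stack over $P$, and $\mathcal F_0$ its restriction to the fiber. Then:

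- **(P1)** every class in $H^i(\mathcal F_0)$ lifts to $H^i(\mathcal F)$ if $H^j(\mathcal F_0)=0$ for $j\ge i+2$;
- **(P2)** $h^0(\mathcal F)\le h^0(\mathcal F_0)$ if $H^j(\mathcal F_0)=0$ for $1\le j\le p$.

We use Annala's Riemann–Roch theorem [An1, Theorem 4.13]. For quasi-projective derived schemes, the Chern character is a natural ring isomorphism $K^0_{\mathbb Q}\to\mathrm{CH}^*_{\mathbb Q}$, and it satisfies the Grothendieck–Riemann–Roch formula for projective quasi-smooth morphisms. In particular, a line bundle with zero rational first Chern class is torsion. Our derived schemes are quasi-projective because they carry ample determinant line bundles [An2].

**Lemma 3.1.** *Let $\mathcal C$ be a finite type open part of the derived stack of sheaves of a fixed class of positive rank, with universal sheaf $G$. Let $A$ be a family of sheaves of class $\alpha$ over a connected projective scheme $Y$. Then*
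$$\lambda(G,A)\cong\lambda(G,A_0)\boxtimes\lambda(G_0,A)\quad\text{on }\mathcal C\times Y,$$
*where $G_0$ is any member of $\mathcal C$.*

*Proof.* For $k,l\gg0$, the surjections $\mathcal O(-kH)^l\to G$ form a quasi-projective derived scheme. It is open in a vector bundle over $\mathcal C$, with complement of large codimension in each fiber. A trivialization over it extends to the whole bundle and then restricts to the zero section. So we may replace $\mathcal C$ by this scheme.

Since the determinant is fixed, we can write
$$\mathrm{ch}\,G=\exp(\eta_G)(\mathrm{ch}\,G_0+\zeta_G),\tag{3.1}$$
where $\eta_G$ comes from the base and $\zeta_G$ has degree at least two. The same holds for $A$. The product $\zeta_G^\vee\zeta_A$ has degree at least four, so it does not contribute to $c_1\lambda(G,A)$.

Hence the two sides differ by a torsion line bundle. Such a bundle comes from a finite cyclic torsor, so it is an exterior product by the Künneth formula. It is trivial on the slices through closed points, and therefore trivial. ∎

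The next lemma globalizes Wiebe's description of a socle by a determinant [Wi].

**Lemma 3.2.** *Let $\mathcal E$ be a perfect complex of rank zero and amplitude $[0,1]$ on a quasi-projective quasi-smooth derived scheme $Q$. Let $\theta$ be its determinant, a section of $\mathcal D=(\det\mathcal E)^{-1}$. Let $i:Q'\to Q$ be the zero locus of a section of $\mathcal E$. Then $\theta$ factors as*
$$\mathcal O_Q\to i_*\mathcal O_{Q'}\to\mathcal D.$$
*If $Q'$ is quasi-smooth, the adjoint map $\mathcal O_{Q'}\to i^!\mathcal D$ is an isomorphism.*

*Proof.* Represent $\mathcal E$ by a map of vector bundles of rank $l$. The data define a morphism from $Q$ to
$$\mathcal U=\big[\{(M,x)\in\mathrm{Mat}_l\times\mathbb C^l: Mx=0\}/GL_l\times GL_l\big],$$
and $Q'$ is the preimage of the smooth substack $\mathcal U'=\{x=0\}$.

The stack $\mathcal U$ is a classical complete intersection, and $\mathcal U'$ is a component of it. By [Wi], the annihilator of the ideal $(x)$ is generated by $\det M$. The higher $\mathcal Ext(\mathcal O_{\mathcal U'},\mathcal O_{\mathcal U})$ vanish because $\mathcal U$ is Gorenstein and $\mathcal U'$ is Cohen–Macaulay of the same dimension. This proves both claims on $\mathcal U$, and the factorization pulls back to $Q$.

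If $Q'$ is quasi-smooth, then so is $Q'\to\mathcal U'$, and hence so is $Q\to\mathcal U$ near $Q'$. This morphism then has finite Tor-amplitude, so $i^!$ commutes with pullback. ∎

### 3.2. Stable pairs and good bundles

Let $\delta$ be a rational polynomial of degree at most one with positive leading coefficient. A nonzero map $f:W\to A$, with $A$ torsion-free, is *$\delta$-stable* if every nonzero proper subsheaf $A_1$ satisfies
$$\frac{\chi(A_1(kH))+\epsilon\,\delta(k)}{\mathrm{rk}\,A_1}<\frac{\chi(A(kH))+\delta(k)}{\mathrm{rk}\,A}\qquad(k\gg0).$$
Here $\epsilon=1$ if $A_1\supset\operatorname{im}f$, and $\epsilon=0$ otherwise. We take the constant term of $\delta$ small and positive, so that equality never occurs. The $\delta$-stable pairs with $A$ of class $\alpha$ then have a fine projective moduli space $Y$, constructed by GIT [Wa].

The definition has the usual consequences for stable pairs $(A,f)$, $(A',f')$ of the same class and a map $g:A\to A'$:
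$$gf=0\ \Rightarrow\ g=0,\qquad\qquad gf=f'\ \Rightarrow\ g\text{ is an isomorphism}.\tag{3.2}$$
We choose the linear coefficient of $\delta$ so that stable pairs are $y$-pairs, for $y$ as in Proposition 2.7. In case (a), $\delta$ is constant. A map to a stable sheaf with stable cokernel of class $\beta$ is $\delta$-stable.

Let $\mathcal A=\mathcal A(\alpha,e)$, with $e\ge y-\mu(\alpha)$. Take $W=\mathcal O(-kH)^l$ with $k,l\gg0$. Then $Y$ is open in the vector bundle $\mathrm{Hom}(W,A)$ over $\mathcal A$, and its complement has large codimension. Scalar automorphisms of $A$ act with weight one on this bundle and trivially on $\Theta_\beta$. Fix $q\ge p$. Lemma 2.1 and depth give
$$H^i(Y,\Theta_\beta)=H^i(\mathcal A,\Theta_\beta)=H^i(M_\alpha,\Theta_\beta)\qquad(i\le q).\tag{3.3}$$
In the same way, $H^0(\mathcal B,\Theta_\alpha)=H^0(M_\beta,\Theta_\alpha)$. Here $\mathcal B=\mathcal B(\beta,e')$, with $e'$ larger than the bounds $O(1)$ in Proposition 2.7.

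Call a stable bundle $N$ of class $\alpha-\beta$ *good* if every $\delta$-stable pair $N\to A$ is injective with cokernel in $\mathcal B$. This condition is open, because the spaces of pairs are proper.

If a cokernel has torsion, the first HN factor $T$ of the torsion has $\mathrm{Ext}^1(T,N)\ne0$. So, by Proposition 2.7, a bundle of defect $O(t)$ is good provided that
$$\mathrm{Ext}^1(T,N)=0\ \text{ for all semistable }T\text{ with }d(T)\le e',\ \nu(T)>\mu(\beta)-t/2.\tag{3.4}$$
By Lemma 2.3, the stable bundles that are not good lie in codimension at least two.

Let $\widetilde Y$ be the derived moduli space of stable pairs $W\to A$ without fixing the determinant. It is smooth over $\mathcal A\times P$, and its fiber over the origin of $P$ is $Y$. We normalize the map to $P$ so that $\det A=\det\alpha\otimes\mathcal L$, up to a line bundle from the base.

We will consider zero loci $Q$ of sections of vector bundles on $\widetilde Y$, of virtual dimension zero. By adjunction, the dualizing complex $\omega_Q$ is the determinant of the cotangent complex. Grothendieck duality gives a trace $\mathrm{Tr}_Q:\mathrm R\Gamma(Q,\omega_Q)\to\mathbb C$. It is computed by a Koszul complex on $\widetilde Y$, so it is compatible with varying the section in families.

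### 3.3. Surjectivity and vanishing

**Theorem 3.3.** *In either case of Proposition 2.7, $H^i(Y,\Theta_\beta)=0$ for all $i>0$, and $\theta$ induces a surjection $H^0(\mathcal B,\Theta_\alpha)^\vee\to H^0(Y,\Theta_\beta)$.*

*Proof.* We express restriction from $\widetilde Y$ to $Y$ as a trace against $\theta$.

*Step 1: a family of zero loci.* Choose a good $N$ and a surjection $W\to N$. By (P1) it lifts to $W\to\widetilde N=N\otimes\mathcal L^{1/n}$ on $X\times P$. Let $\varphi:W'\to W$ be the kernel. For $A\in\mathcal A$ we have $\mathrm{Ext}^2(N,A)=0$ by slopes. So $\mathrm{RHom}(W',A)$ is a vector bundle on $\widetilde Y$.

For $\tau\in\mathbb A^1$, let $Q_\tau\subset\widetilde Y$ be the zero locus of its section $\tau f\varphi$. Put $N_\tau=\mathrm{cone}(\tau\varphi)$. On $Q_\tau$ there is a map $N_\tau\to A$; call its cone $B$. The class $[B]=[A]+[W']-[W]$ is defined on all of $\widetilde Y$ and has fixed determinant. The tangent complex of $Q_\tau$ has class $-\mathrm{RHom}(B,A)$. So $Q_\tau$ has virtual dimension zero and $\omega_{Q_\tau}=\lambda(B,A)$. Since $N$ is good, $B$ defines a morphism $Q_1\to\mathcal B$.

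Let $(A',f')$ be the universal pair on a second copy of $Y$. On $Q_\tau\times Y$ consider
$$\mathcal E=\mathrm{RHom}(B,A')[1]=\mathrm{cone}\big(\mathrm{RHom}(A,A')\to\mathrm{RHom}(N_\tau,A')\big).$$
The last complex has amplitude $[0,1]$, and the map is injective on $\mathrm{Hom}(A,A')$ by (3.2). So $\mathcal E$ has amplitude $[0,1]$, and $\theta(B,A')$ is defined for every $\tau$.

*Step 2: splitting the line bundle.* Lemma 3.1, applied to $A\oplus W'$, gives an isomorphism
$$\lambda(B,A')\cong\lambda(B,A_0)\boxtimes\Theta_\beta\quad\text{on }\widetilde Y\times Y.\tag{3.5}$$
Applied to $B\oplus W$, it gives such an isomorphism on $\mathcal B\times Y$. We claim that the two can be chosen to agree on $Q_1\times Y$.

On $Q_1$, both $A\oplus W'$ and $B\oplus W$ degenerate to $B\oplus\widetilde N\oplus W'$ by scaling an extension class. Use a single splitting, on a stack $\mathcal C$ containing all these sheaves. Along either degeneration the line bundles are constant, by additivity. So the splitting varies by a $\mathbb G_m$-invariant unit on $Q_1\times\mathbb A^1\times Y$. Such a unit is constant along $\mathbb A^1$, which proves the claim.

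*Step 3: the trace.* Put $\widetilde\Theta=\lambda(B,A)\otimes\lambda(B,A_0)^{-1}$ on $\widetilde Y$. By (3.5) it restricts to $\Theta_\beta$ on $Y$. For $a\in H^i(\widetilde Y,\widetilde\Theta)$, define
$$\Phi_\tau(a)=\mathrm{Tr}_{Q_\tau}\big(a\cdot\theta(B,A')\big)\in H^i(Y,\Theta_\beta).$$
This is a polynomial in $\tau$. Rescaling $W'$ rescales $\tau$, and it acts on $\lambda(B,A)$ and $\lambda(B,A_0)$ with the same weight. So the polynomial is invariant, and $\Phi_0=\Phi_1$.

At $\tau=0$ we have $N_0=W\oplus W'[1]$, and $(f',0):N_0\to A'$ gives a section of $\mathcal E$. Its zero locus classifies factorizations of $(f',0)$ through a map $A\to A'$. By (3.2) such a map is an isomorphism. Hence the zero locus is $Y$, embedded diagonally. Lemma 3.2 and transitivity of the trace give $\Phi_0(a)=a|_Y$, up to a nonzero constant which we normalize to one.

At $\tau=1$, Step 2 shows that $\theta$ is pulled back from $\mathcal B\times Y$. Write it as $\sum b_j\otimes a_j$, with $b_j\in H^0(\mathcal B,\Theta_\alpha)$ and $a_j\in H^0(Y,\Theta_\beta)$. We obtain
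$$a|_Y=\sum_j\mathrm{Tr}_{Q_1}(a\,b_j)\,a_j.\tag{3.6}$$

*Step 4: conclusion.* For $i>0$ the right side of (3.6) vanishes for degree reasons. So no nonzero class in $H^i(Y,\Theta_\beta)$ lifts to $\widetilde Y$. But by (P1), the top nonzero cohomology group of $\Theta_\beta$ does lift. Hence all higher cohomology vanishes. By (P1) again, every section lifts, and (3.6) proves surjectivity. ∎

### 3.4. A pairing that detects sections on the other side

For a good $N$, let $Q(N)$ be the derived space of stable pairs $N\to A$. This time we do not twist $N$. Then $Q(N)$ is a zero locus in $\widetilde Y$ with $\omega_{Q(N)}=\lambda(B,A)$. The cokernel $B$ has determinant $\det\beta\otimes\mathcal L$, so $B^\natural=B\otimes\mathcal L^{-1/s}$ defines a morphism $Q(N)\to\mathcal B$. Put $A^\natural=A\otimes\mathcal L^{-1/r}$ and
$$\gamma=r/s^2,\qquad \Theta^\gamma=\lambda(B_0\otimes\mathcal L^\gamma,A)\quad\text{on }\mathcal A\times P.$$
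As before, $\Theta^\gamma$ does not depend on $B_0$.

**Proposition 3.4.** *On $Q(N)$ there are isomorphisms $\Theta_\alpha\otimes\Theta^\gamma\cong\omega_{Q(N)}$ such that the pairing*
$$(b,a)=\mathrm{Tr}_{Q(N)}(ba),\qquad b\in H^0(\mathcal B,\Theta_\alpha),\quad a\in H^0(\mathcal A\times P,\Theta^\gamma),$$
*does not depend on the good bundle $N$. Let $0\to N'\to A'\to B'\to0$ be exact, with $N'$ good and $A',B'$ stable of classes $\alpha,\beta$. If $b(B')\ne0$, then $(b,-)\neq0$.*

*Proof. Step 1: the base.* Let $\Sigma$ be the scheme of surjections $W\to N$ with $N$ good. Its regular functions are constant. Indeed, the fibers of $\Sigma$ over the moduli space are complements of codimension at least two in projective spaces. The good locus is normal, and its complement in its closure in the projective Donaldson–Uhlenbeck compactification [HL, §8.2] has codimension at least two, because $n\ge2$.

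The spaces $Q(N)$ are the fibers of a zero locus $\mathcal Q\subset\widetilde Y\times\Sigma$.

*Step 2: the line bundles.* We work on $\widetilde Y\times\Sigma$ with the class $[B]=[A]-[N]$. Let $\ell=c_1(\mathcal L)$. In the notation of (3.1), let $u_A$ and $u_B$ be the degree one parts of $\int_X\ell\,\zeta_{A^\natural}$ and $\int_X\ell\,\zeta_{B^\natural}$.

We compute modulo classes pulled back from $\Sigma\times P$ that vanish on $\Sigma$. The relation $\mathrm{ch}\,A=\mathrm{ch}\,B+\mathrm{ch}\,N$ gives $u_A\equiv u_B$. Riemann–Roch gives
$$c_1\lambda(B,A)\equiv c_1\lambda(B^\natural,A_0)+c_1\lambda(B_0,A^\natural)+\Big(\frac1r-\frac1s\Big)(su_A+ru_B),$$
$$c_1\Theta^\gamma\equiv c_1\lambda(B_0,A^\natural)+\Big(\frac1r-\gamma\Big)su_A.$$
By the choice of $\gamma$, both last terms are $(s/r-r/s)u_A$.

Consequently $\lambda(B^\natural,A_0)\otimes\Theta^\gamma$ and $\lambda(B,A)\otimes\mathcal M$ differ by a torsion line bundle, for some line bundle $\mathcal M$ on $\Sigma\times P$ that is trivial on $\Sigma$. Here we use that such line bundles form a divisible group. The torsion bundle is trivial on $Y\times\Sigma$ by Lemma 3.1. Since the units there are constant, the corresponding finite torsor is trivial. So the torsion bundle is trivial.

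*Step 3: constancy.* The trace along $\mathcal Q\to\Sigma\times P$ sends $ba$ to $H^0(\Sigma\times P,\omega_P\otimes\mathcal M)$. The lowest cohomology sheaf of $\omega_P\otimes\mathcal M$ is $\mathcal O_\Sigma$, in degree zero. So this group is $H^0(\Sigma,\mathcal O)=\mathbb C$. The value of the resulting constant function at $N$ is $\mathrm{Tr}_{Q(N)}(ba)$.

*Step 4: evaluation.* Take $a=\theta(B'\otimes\mathcal L^\gamma,A)$, which is defined because $\mathrm{Hom}(B',A)=0$. We compute on $Q(N')$. By (P1), the given extension lifts to a map $B'\otimes\mathcal L^\gamma\to N'[1]$ over $P$. Composing with $N'[1]\to A[1]$ gives a section of $\mathrm{RHom}(B'\otimes\mathcal L^\gamma,A)[1]$.

By (3.2), its zero locus classifies isomorphisms between the pair $N'\to A$ and the lifted extension, taken at the point of $P$ given by $\det A$. The lifted extension has determinant $\det\alpha\otimes\mathcal L^{s\gamma}$. So the zero locus is the derived fixed locus of multiplication by $s\gamma=r/s$ on $P$. Since $r\ne s$, this is a reduced point. By Lemma 3.2, $(b,a)$ is a nonzero multiple of $b(B')$. ∎

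### 3.5. Proof of the main theorems

Put $\alpha=v^\vee\otimes K$ and $\beta=w$. For a vector bundle $E$ and $A=E^\vee\otimes K$, Serre duality identifies $\mathrm{RHom}(F,A)$ with $\mathrm R\Gamma(E\otimes F)^\vee[-2]$. Since $r\ge3$, Lemma 2.1 shows that $M_v$ and $M_\alpha$ agree outside codimension two. So $\mathbf D$ is the map in Theorem 3.3. The parameter $t$ is large when the discriminants are, by (2.1).

Fix the constant bounding the defect in Proposition 2.8. Then fix $\kappa$ so that Propositions 2.8 and 2.7(a) hold. If $\Delta(\alpha)<\kappa t$, we are in case (b) of Proposition 2.7. So Theorem 3.3 applies to every pair $(\alpha,\beta)$, and $\mathbf D$ is surjective.

Together with (3.3), this also gives the first assertion of Theorem 1.2. Under the additional hypotheses of that theorem, $Y\to M_\alpha$ is étale locally a projective bundle, so all higher cohomology vanishes. It remains to prove
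$$h^0(M_\beta,\Theta_\alpha)\le h^0(M_\alpha,\Theta_\beta).\tag{3.7}$$
By the vanishing and (P2), for any fixed $e$ we have:

$(*)$ *A line bundle on $\mathcal A(\alpha,e)\times P$ extending $\Theta_\beta$ has at most $h^0(M_\alpha,\Theta_\beta)$ independent sections.*

**The case $\Delta(\alpha)\ge\kappa t$.** The bundles $N$ of Proposition 2.8 satisfy (3.4), so they are good. A nonzero section of $\Theta_\alpha$ is nonzero at some generic $B'$. So the pairing of Proposition 3.4 has no left kernel, and $(*)$ gives (3.7).

**The case $\Delta(\alpha)<\kappa t$.** Here a generic $B'$ need not be a cokernel at all. We enlarge $\alpha$ by multiplying sections by an auxiliary theta function. We may assume $H^0(M_\beta,\Theta_\alpha)\ne0$.

*Step 1: an auxiliary class.* Fix a stable bundle $B_1$ of rank $s$ and determinant $\det\beta$. Up to twisting by $H$, finitely many choices suffice for all $\beta$. By the Mehta–Ramanathan theorem, $B_1$ is semistable on a smooth curve in some multiple of $H$. By Faltings' theorem [Fa], that curve carries a nonzero bundle $T$ with $\mathrm{RHom}(B_1,T)=0$.

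Modifying $B_1$ at points off the curve gives a point of $M_\beta$ with the same vanishing. So $\lambda(-,T)^{-1}$ has a nonzero section on $M_\beta$.

Put $u=\alpha-k[T]$ and $\alpha^+=\alpha+u$, for a large constant $k$. Then $\chi(\beta,u)=\chi(\beta,\alpha^+)=0$, and $H^0(M_\beta,\Theta_u)\ne0$. The slopes of $u$ and $\alpha^+$ are $\mu(\alpha)-O(1)$. By (2.1), their discriminants are $O(t)$, and they exceed any prescribed multiple of $t$ when $k$ is large.

Choose $k$ so that the case already proved applies to $(u,\beta)$ and Proposition 2.8 applies to $(\alpha^+,\beta)$. By the former, $\theta_U=\theta(-,U)$ is nonzero for generic $U\in M_u$.

*Step 2: a special good bundle.* Proposition 2.8 also applies to the pair $(\alpha^+-\beta,\,u)$. Indeed, the ranks differ by $n\geq 2$, the difference of slopes is of order $t$, the Euler pairing is $O(t)$, and $\Delta(\alpha^+-\beta)$ is at least a positive multiple of $t^2$. We obtain a surjection $N^+\to U$ from a stable bundle of class $\alpha^+-\beta$ and defect $O(t)$. Its kernel satisfies (3.4) by Proposition 2.8, and $U$ satisfies (3.4) by Lemma 2.3. Hence so does $N^+$.

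Now choose $\delta$ for $(\alpha^+,\beta)$ as in Proposition 2.7(b), allowing the defects obtained so far. Then $N^+$ is good, and so are the bundles that Proposition 2.8 provides for $(\alpha^+,\beta)$. Write $\mathcal A^+=\mathcal A(\alpha^+,e^+)$ for a large constant $e^+$. Since $\mathcal B$ is integral, Proposition 3.4 for $(\alpha^+,\beta)$ shows that the pairing
$$H^0(\mathcal B,\Theta_\alpha)\times H^0(\mathcal A^+\times P,\Theta^\gamma)\to\mathbb C,\qquad (b,a)\mapsto\mathrm{Tr}_{Q(N^+)}(b\,\theta_U\,a),\tag{3.8}$$
has no left kernel.

*Step 3: the rank of this pairing.* On $Q(N^+)$, the section $\theta_U$ is the determinant of $\mathrm{RHom}(B,U\otimes\mathcal L^{1/s})[1]$. We have $\mathrm{Ext}^2(N^+,U)=0$ by slopes, so (P1) lifts our surjection to $N^+\to U\otimes\mathcal L^{1/s}$. Composing it with $B\to N^+[1]$ gives a section of this complex. Let $Q'$ be its zero locus. By Lemma 3.2, the value of (3.8) depends on $a$ only through $a|_{Q'}$.

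On $Q'$ the surjection extends to the middle term $A^+$ of the universal sequence. This gives
$$0\to A\to A^+\to U\otimes\mathcal L^{1/s}\to0.$$
The kernel $A$ is torsion-free of class $\alpha$, with $\mu_{\max}(A)\le\mu_{\max}(A^+)$. So it lies in $\mathcal A(\alpha,e)$ for a fixed $e$. We take $e^+$ large enough that $\mathcal A^+$ contains all extensions of $U$ by such sheaves. Then $Q'\to\mathcal A^+\times P$ factors through the stack $\mathcal X$ of these extensions, which is the total space of a perfect complex over $\mathcal A(\alpha,e)\times P$.

By additivity, $\Theta^\gamma|_{\mathcal X}$ is pulled back from a line bundle on $\mathcal A(\alpha,e)\times P$ extending $\Theta_\beta$. Scalar automorphisms of $A$ act trivially on that line bundle and with weight one on the extension class. So all its sections over $\mathcal X$ come from the base.

By $(*)$, the pairing (3.8) has rank at most $h^0(M_\alpha,\Theta_\beta)$. This proves (3.7), and completes the proofs of Theorems 1.1 and 1.2. ∎
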